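\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}

\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\pk}{\prec_{\K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{ga-tp}}
\newcommand{\rest}{\restriction}
\newcommand{\fa}{\mathfrak a}

\begin{document}

\title{Transfer of Categoricity in Classes with No Maximal Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The result of this paper is the following.\\
{\bf Main Theorem:} {\em Assume $\diamondsuit(\{\alpha<\omega_{n+1}\mid\cf(\alpha)=\aleph_n\})$ for every $n<\omega$. Let $\K$ be an abstract elementary class with no maximal models and with L\"owenheim-Skolem number $\aleph_0$. If $\K$ is categorical in some $\lambda\geq\aleph_\omega$, then $\K$ is categorical in every cardinal $\geq\min(\lambda,\beth_{(2^{\aleph_0})^+})$.}

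Thus, under these diamonds, Shelah's categoricity conjecture holds for such classes with its original threshold. No amalgamation, tameness or large cardinal is assumed. By a recent example, the theorem fails if maximal models are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Our context is that of abstract elementary classes (AECs) in which every model has a proper extension, but which need not have the amalgamation property. The basic theory of AECs, Galois types and Ehrenfeucht-Mostowski models can be found in \cite{Ba} and \cite{Sh h}.

Write $H_1=\beth_{(2^{\LS(\K)})^+}$. Shelah's categoricity conjecture says that an AEC which is categorical in one cardinal $\geq H_1$ is categorical in all of them. For classes with amalgamation, Vasey \cite{Vas1} proved it from the weak GCH, building on \cite{Sh394} and \cite{ShVa2}. Two recent preprints concern arbitrary AECs. By \cite{OA2}, the conjecture holds in ZFC when $H_1$ is replaced by a sufficiently large threshold. By \cite{OA1}, under CH it fails with the threshold $H_1$, already for $\LS(\K)=\aleph_0$.

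In 1999, Shelah and Villaveces \cite{ShVi} proposed to attack the conjecture for classes with no maximal models, using GCH and diamond-like principles in place of amalgamation. Vasey \cite{Vas1} obtained the eventual form of the conjecture in their context, without an explicit threshold. The question with which the program began has remained open.

\begin{question}[Threshold problem]\label{q}
Let $\K$ be an AEC with no maximal models which is categorical in some cardinal $\geq H_1$. Is $\K$ categorical in every cardinal $\geq H_1$, at least in the presence of enough diamonds?
\end{question}

We answer Question \ref{q} for $\LS(\K)=\aleph_0$. Let $\diamondsuit_{<\omega}$ be the statement that $\diamondsuit(\{\alpha<\omega_{n+1}\mid\cf(\alpha)=\aleph_n\})$ holds for all $n<\omega$. It is true in $L$, and it implies $2^{\aleph_n}=\aleph_{n+1}$ for all $n$.

\begin{theorem}[Main Theorem]\label{main}
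Assume $\diamondsuit_{<\omega}$. Let $\K$ be an AEC with no maximal models and $\LS(\K)=\aleph_0$. Then the class of infinite cardinals in which $\K$ is categorical is either a finite subset of $\{\aleph_n\mid n<\omega\}$ or an end segment $[\chi,\infty)$ with $\chi<H_1$.
\end{theorem}

The proof uses the method by which Grossberg, VanDieren and Villaveces \cite{GVV} obtained the uniqueness of limit models. They build an array whose rows are towers, and they keep enough independence from one row to the next for the array to witness a limit model in both directions. We apply this first to countable models, then to limit pairs of countable models, then to limit pairs of limit pairs, and so on. This produces cubes of every finite dimension. If the cube in some dimension were not unique, the diamonds would give a model of cardinality $<\aleph_\omega$ that embeds in no Ehrenfeucht-Mostowski model. The unique cubes yield good frames in all the $\aleph_n$, and a theorem of Shelah and Vasey then applies.

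The last section compares the argument with earlier work and says what we leave open.

\section{The Setting}

A nonempty AEC $\K$ with no maximal models has arbitrarily large models. If $\LS(\K)=\aleph_0$, it therefore has an Ehrenfeucht-Mostowski blueprint in a countable vocabulary. Fix one, and let $E(I)\in\K$ be the model built on the linear order $I$. Order embeddings induce $\K$-embeddings. The following is in force through Section \ref{s:cat}.

\begin{assumption}\label{assm}
\begin{enumerate}
\item $\diamondsuit_{<\omega}$ holds.
\item $\K$ is a nonempty AEC with no maximal models and $\LS(\K)=\aleph_0$.
\item\label{embed} Every model of cardinality $<\aleph_\omega$ has a $\K$-embedding into $E(I)$ for some well-order $I$.
\end{enumerate}
\end{assumption}

Clause (\ref{embed}) holds if $\K$ is categorical in some $\lambda\geq\aleph_\omega$ or in infinitely many $\aleph_n$. Indeed, the given model extends to one whose size $\lambda$ is a categoricity cardinal, and that extension is isomorphic to $E(\lambda)$.

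We use the diamonds in the following form.

\begin{lemma}[Guessing]\label{guess}
Let $\nu=\aleph_{j+1}$, and let $I$ be a well-order with $|I|\leq\nu$. There is a sequence $\langle(J_\alpha,g_\alpha)\mid\alpha<\nu\rangle$ with the following property. Suppose that $N\in\K$ has universe contained in $\nu$, and is the union of a $\pk$-increasing chain $\langle N_\alpha\mid\alpha<\nu\rangle$ of models of size $<\nu$ which is continuous at ordinals of cofinality $\aleph_j$. Let $g:N\to E(J)$ be a $\K$-embedding, where $J\supseteq I$ is a well-order. Then, after discarding unused points of $J\setminus I$ and renaming the others, there is $\alpha$ of cofinality $\aleph_j$ such that $I\subseteq J_\alpha\subseteq J$ as orders and $g_\alpha=g\rest N_\alpha:N_\alpha\to E(J_\alpha)$.
\end{lemma}

\begin{proof}
Regard $I$ and $J\setminus I$ as subsets of two disjoint copies of $\nu$. For $u\in J\setminus I$ let $r(u)$ be the least element of $I$ above $u$, or $\infty$ if there is none. The order of $J$ is determined by $I$, by $r$ and by the order of $J\setminus I$. Code by a subset of $\nu$ the last two objects, together with a term and a tuple naming $g(x)$ for each $x\in N$. For all $\alpha$ of cofinality $\aleph_j$ in some club, $N_\alpha$ has universe $N\cap\alpha$, and the part of the code below $\alpha$ describes $g\rest N_\alpha$ and the order on $I\cup((J\setminus I)\cap\alpha)$. Obtain $(J_\alpha,g_\alpha)$ by decoding the diamond sequence.
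\end{proof}

\begin{definition}[Cubes]
An \emph{$m$-cube} is a family $X=\langle X(s)\mid s\subseteq m\rangle$ of models of $\K$ such that $X(s)\pk X(t)$ for $s\subseteq t$, and $X(s)\cap X(t)=X(s\cap t)$ for all $s,t$. Its \emph{top} is $X(m)$. An \emph{$m$-boundary} is such a family indexed by the proper subsets of $m$, and $\partial X$ is the boundary obtained by omitting the top of $X$.

For $u\subseteq v\subseteq m$, the vertices $X(s)$ with $u\subseteq s\subseteq v$ form a \emph{face} of $X$. In each direction $i<m$ the cube divides into a \emph{lower facet} ($i\notin s$) and an \emph{upper facet} ($i\in s$). The facets of a boundary are its lower facets. We write $(X,Y)$ for the cube whose lower and upper facets in the last direction are $X$ and $Y$.

We view a cube as a structure, namely its top with a predicate for each vertex. For $m$-cubes $X$ and $Y$, we write $X\leq Y$ if $X(s)\pk Y(s)$ for all $s$ and $X$ is an $L_{\infty,\omega}$-elementary substructure of $Y$.
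\end{definition}

A $0$-cube is a model. An embedding of cubes is an isomorphism onto a $\leq$-substructure. We rename elements without comment in order to turn commuting embeddings into inclusions. The relation $\leq$ passes to corresponding faces.

Given a countable cube $Q$, call a cube \emph{$Q$-like} if it is $L_{\infty,\omega}$-equivalent to $Q$. Some countable fragment contains the Scott sentence of $Q$ and formulas defining its orbits on finite tuples. The chain theorem and the L\"owenheim-Skolem theorem for this fragment give the following.

\begin{fact}\label{scott}
\begin{enumerate}
\item An inclusion between copies $X,Y$ of $Q$ is $L_{\infty,\omega}$-elementary iff each finite tuple of $X$ is fixed by some isomorphism $X\cong Y$.
\item The union of a $\leq$-chain of $Q$-like cubes is $Q$-like and is its least $\leq$-upper bound. If $X\leq Z$, $Y\leq Z$ and $X\subseteq Y$, then $X\leq Y$.
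\item\label{club} Let $\nu$ be regular and uncountable. Let $X$ be the union of a vertexwise $\pk$-increasing continuous chain $\langle X_\alpha\mid\alpha<\nu\rangle$ of cubes of size $<\nu$. If $X$ is $Q$-like, or if every $X_\alpha$ is, then $X_\alpha\leq X$ for club many $\alpha$.
\item Let $\fa$ be a countable elementary submodel of a large $H(\theta)$ containing the objects under discussion. Call $X\cap\fa$ the \emph{trace} of $X$. Then $X$ is $Q$-like iff its trace is isomorphic to $Q$, and in that case $X\cap\fa\leq X$. For $Q$-like cubes with $X(s)\pk Y(s)$ for all $s$, we have $X\leq Y$ iff $X\cap\fa\leq Y\cap\fa$.
\end{enumerate}
\end{fact}

\begin{definition}[Limit classes]
Let $\C$ be the class of all copies of one countable cube, ordered by $\leq$. We say that $Y\geq X$ is \emph{universal over $X$} if every $Z\geq X$ in $\C$ embeds into $Y$ over $X$. We call $\C$ a \emph{limit class} if its members have proper universal extensions in $\C$.

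In a limit class, $Y$ is a \emph{limit over $X$}, written $X<Y$, if $Y$ is the union of a chain $X=X_0\leq X_1\leq\cdots$ with each $X_{n+1}$ universal over $X_n$. We let $\C^+$ be the class of cubes $(X,Y)$ with $X<Y$.
\end{definition}

A limit class has amalgamation, so Galois types of finite tuples over its members make sense. The usual back-and-forth arguments give the next fact. In particular, all members of $\C^+$ are isomorphic.

\begin{fact}\label{limits}
Let $\C$ be a limit class.
\begin{enumerate}
\item If $X<Y$ and $X'<Y'$, then every $h:X\cong X'$ extends to an isomorphism $Y\cong Y'$. If $a\in Y$, $a'\in Y'$ and $h(\tp(a/X))=\tp(a'/X')$, the extension can be chosen to send $a$ to $a'$.
\item If $X\leq Y<Z$, then $X<Z$. The union of a $<$-chain of countable limit length is a limit over each of its members.
\item If $X<Y$, each finite tuple of $Y$ lies in some $Y^*$ with $X<Y^*<Y$.
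\end{enumerate}
\end{fact}

\begin{definition}
A \emph{placement} of a boundary $S$ is a compatible family $f$ of $\K$-embeddings of its vertices into $E(I)$, for a specified well-order $I$. A cube with boundary $S$ \emph{fits} $f$ if for some well-order $J\supseteq I$ its top has a $\K$-embedding into $E(J)$ extending $f$. We use the same words for a single model and its extensions.
\end{definition}

The first part of the next proof adapts the density of amalgamation bases in \cite{ShVi}. The back-and-forth argument is of the kind used in \cite{ShVa1} to obtain a countable superlimit.

\begin{theorem}[The countable core]\label{core}
There is a countable $M\in\K$ such that the class $\C_0$ of its copies has the following properties.
\begin{enumerate}
\item\label{dense} Every countable $\pk$-extension of a member of $\C_0$ extends to a member of $\C_0$.
\item\label{same} On $\C_0$ the relations $\pk$ and $\leq$ agree.
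\item $\C_0$ is a limit class.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a countable model \emph{pinned} if it has a placement $f$ in some $E(I)$ which all of its countable extensions fit. We may take $I$ countable. Form $I^*$ by inserting a copy of $\mathbb Q$ immediately below each point of $I$ and at the top. Every countable order containing $I$ embeds into $I^*$ over $I$. So a pinned model has a countable extension into which all its countable extensions embed over it. In this proof, ``universal'' has that meaning.

Every countable $N_0$ has a pinned extension. Otherwise build a strictly increasing continuous chain $\langle N_\alpha\mid\alpha<\omega_1\rangle$ of countable models, using the guesses of Lemma \ref{guess} for $I=\emptyset$. Whenever $g_\alpha$ is a placement of $N_\alpha$, choose $N_{\alpha+1}$ not fitting it. The union contradicts Assumption \ref{assm}(\ref{embed}).

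Now build another such chain, in which each $N_{\alpha+1}$ is pinned and $N_{\alpha+2}$ is universal over $N_{\alpha+1}$. At a limit $\delta$, if $N_\delta$ is not pinned and $g_\delta$ is a placement of it, require that $N_{\delta+1}$ does not fit $g_\delta$. By the same argument, $M=N_\delta$ is pinned for some limit $\delta$. We have $M=\bigcup_{n<\omega}M_n$ with $M_{n+1}$ universal over $M_n$.

A countable extension of $M$ embeds into $M_1$, which gives (1). For (2), let $M\pk M'=\bigcup_m M'_m$, where $M'$ is a copy of $M$ with the corresponding chain. Let $a$ be a finite tuple in $M_n\cap M'_m$. Embed $M'$ into $M_{n+1}$ over $M_n$ and restrict to $M'_m$. Using universality in the two chains alternately, extend this map to an isomorphism $M'\cong M$. It fixes $a$, so $M\leq M'$. Finally, $M$ is pinned and not maximal, so (3) follows from (1) and (2).
\end{proof}

\section{Finitely Based Types}

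In this section $\C$ is an arbitrary limit class, and all cubes named by a single letter belong to $\C$. A type over $X$ is \emph{based on} a finite tuple $c\in X$ if it is fixed by $\Aut(X/c)$. For $X\leq X'$, a type over $X'$ is \emph{free over $X$} if it is based on a tuple from $X$.

\begin{lemma}\label{based}
Every type is based on a finite tuple.
\end{lemma}

\begin{proof}
Let $a\in Y>X$ realize the type. By Fact \ref{limits}, restriction is a continuous homomorphism from the automorphism group of $(X,Y)$ onto $\Aut(X)$. A continuous surjective homomorphism of Polish groups is open \cite{Ga}. So the image of the stabilizer of $a$ contains some $\Aut(X/c)$.
\end{proof}

Let $p$ be a type over $X$ based on $c$, and let $X\leq X'$. All isomorphisms $X\cong X'$ fixing $c$ send $p$ to the same type, which we denote by $p^{X'}$. Concatenating two bases shows that it does not depend on $c$. We call $\C$ \emph{coherent} if $p^{X'}$ always extends $p$. It suffices to check this when $X<X'$. For in general we may take $X''>X'$, and then $p^{X''}$ extends both $p$ and $p^{X'}$.

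\begin{lemma}\label{free}
Suppose that $\C$ is coherent.
\begin{enumerate}
\item If $X\leq X'$, then $p^{X'}$ is the only extension of $p$ to $X'$ that is free over $X$. A tuple of $X$ is a base of $p$ iff it is a base of $p^{X'}$.
\item\label{cont} If $X\leq X'\leq X''$, a type over $X''$ is free over $X$ iff it is free over $X'$ and its restriction to $X'$ is free over $X$. A type over the union of a countable chain is free over the first member if its restriction to each member is.
\item\label{crit} Let $X<Y$, $X'<Y'$, $X\leq X'$ and $Y\leq Y'$. Then $(X,Y)\leq(X',Y')$ iff $\tp(a/X')$ is free over $X$ for every finite $a\in Y$.
\item\label{trans} Let $(X,Y)\leq(X',Y')$ in $\C^+$. If a type $q$ over $Y'$ is free over $Y$, then $q\rest X'$ is free over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $q$ be a type over $X'$ based on $c\in X$, and let $h:X\cong X'$ fix $c$. Then $q=(h^{-1}q)^{X'}$, so $q\rest X=h^{-1}q$ by coherence. Both assertions follow.

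(2) The first assertion follows from (1). For the second, the type is free over some member of the chain by Lemma \ref{based}.

(3) For the forward direction, use an isomorphism of the two pairs that fixes $a$ and a base of $\tp(a/X)$. Conversely, let $c\in X$ be a base of $\tp(a/X')$. An isomorphism $X\cong X'$ fixing $c$ sends $\tp(a/X)$ to $\tp(a/X')$. So it extends to an isomorphism of the pairs fixing $a$.

(4) Let $q$ be based on $b\in Y$, and let $\tp(b/X')$ be based on $c\in X$. Take $Y''>Y'$. Any $h\in\Aut(X'/c)$ extends to an automorphism of $Y''$ fixing $b$. This automorphism fixes $q^{Y''}$, so $h$ fixes $q\rest X'$.
\end{proof}

The next lemma is a form of the Shelah-Villaveces argument against long splitting chains \cite{ShVi}.

\begin{lemma}\label{coh0}
$\C_0$ is coherent.
\end{lemma}

\begin{proof}
Let $p$ be a type over $X_0$ based on $c$. Take a continuous $<$-chain $\langle X_\alpha\mid\alpha<\omega_1\rangle$, and $b_\alpha\in X_{\alpha+1}$ realizing $p^{X_\alpha}$. We may assume that the union is a $\K$-submodel of $E(\gamma)$ for an ordinal $\gamma$. Choose an increasing continuous chain of countable sets $I_\alpha\subseteq\gamma$ with $X_\alpha\subseteq E(I_\alpha)$.

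Write $b_\alpha=t_\alpha(u_\alpha)$, with $t_\alpha$ a tuple of terms and $u_\alpha$ an increasing tuple from $\gamma$. For each coordinate $v$ of $u_\alpha$, record whether $v\in I_\alpha$, and record the least element of $I_\alpha\cup\{\gamma\}$ that is $\geq v$. By Fodor's lemma there are $\delta<\delta'$ with the same terms and the same records. Then $u_\delta$ and $u_{\delta'}$ have the same order type over $I_\delta$.

Extend the order isomorphism $I_\delta\cup u_\delta\to I_\delta\cup u_{\delta'}$ to an embedding of $\gamma$ into a linear order $J\supseteq\gamma$. In $E(J)$ this amalgamates $X_{\delta+1}$ and $X_{\delta'+1}$ over $X_\delta$, identifying $b_\delta$ with $b_{\delta'}$. By Theorem \ref{core}(\ref{dense}) there is such an amalgam in $\C_0$. So $p^{X_{\delta'}}$ extends $p^{X_\delta}$. Every pair $X_0<X'$ is isomorphic to $(X_\delta,X_{\delta'})$ over $c$, and the lemma follows.
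\end{proof}

\begin{definition}
A limit class $\C$ has \emph{existence} if there are $(X,Y)\leq(X',Y')$ in $\C^+$ with $X<X'$. It has \emph{uniqueness} if whenever $X<X'$ and $(X,Y)\leq(X',Y_\ell)$ in $\C^+$ for $\ell=1,2$, there are embeddings of $Y_1$ and $Y_2$ into a member of $\C$ which agree on $Y\cup X'$.
\end{definition}

\begin{lemma}\label{ext}
If $\C$ has existence, then it is coherent. Moreover, for all $X<Y$ and $X\leq X'$ there is, after renaming, $Y'$ with $(X,Y)\leq(X',Y')$ in $\C^+$.
\end{lemma}

\begin{proof}
If $X<X'$, such a $Y'$ exists by Fact \ref{limits}(1). In this case let $a\in Y$ realize a type $p$ over $X$. An isomorphism of the pairs fixing $a$ and a base of $p$ shows that $\tp(a/X')=p^{X'}$. So $\C$ is coherent. For general $X'$, take $X''>X'$ and $(X,Y)\leq(X'',Y')$. Then $(X,Y)\leq(X',Y')$ by Lemma \ref{free}.
\end{proof}

\begin{lemma}[Symmetry]\label{sym}
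Suppose that $\C$ has existence and uniqueness. If $(X,Y)\leq(X',Y')$ in $\C^+$, with $X<X'$ and $Y<Y'$, then $(X,X')\leq(Y,Y')$.
\end{lemma}

\begin{proof}
Let $a\in X'$ be finite and $q=\tp(a/Y)$. By Lemma \ref{free}(\ref{crit}) we must show that $q$ is free over $X$. Each $g\in\Aut(Y/X)$ gives a second embedding of $(X,Y)$ into $(X',Y')$. Uniqueness, applied to this embedding and the inclusion, shows that $g(q)=q$.

Choose $X<Y^*<Y$ such that $Y^*$ contains a base $b$ of $q$. By existence there are $(X,Z)\leq(Y^*,W)$ in $\C^+$. A limit over $W$ is isomorphic to $Y$ over $Y^*$, so we may assume $W<Y$. Then $(X,Z)\leq(Y^*,Y)$ and $Z<Y$. By Fact \ref{limits}(1), some $g\in\Aut(Y/X)$ maps $Y^*$ onto $Z$. Thus $q=g(q)$ is based on $g(b)\in Z$. By Lemma \ref{free}(\ref{trans}), $q\rest Y^*$ is free over $X$. As $q$ is free over $Y^*$, it is free over $X$.
\end{proof}

\section{Towers}

We obtain existence from an array with $\omega_1$ rows, each of which is a tower. The first column will be a chain of limits. Each row of limit index will witness that its union is a limit over its first entry. The following lemma says that this is enough.

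\begin{lemma}\label{reflect}
Let $\C$ be a limit class, and let $\langle X_\alpha\rangle$ and $\langle Y_\alpha\rangle$ be continuous $\leq$-chains in $\C$ of length $\omega_1$. Suppose that $X_\alpha<Y_\alpha$ and $X_\alpha<X_\beta$ whenever $\alpha<\beta$. Then $\C$ has existence.
\end{lemma}

\begin{proof}
The pairs $(X_\alpha,Y_\alpha)$ are all isomorphic, so Fact \ref{scott}(\ref{club}) applies.
\end{proof}

\begin{theorem}\label{ex0}
$\C_0$ has existence.
\end{theorem}

\begin{proof}
Here a \emph{tower} is a continuous chain $\langle X_i\mid i\leq\gamma\rangle$ in $\C_0$, with $\gamma<\omega_1$, together with elements $b_i\in X_{i+1}$ for $i<\gamma$. A second tower \emph{extends} it if it is at least as long, has the same $b_i$ for $i<\gamma$, satisfies $X_i\leq X'_i$, and makes each $\tp(b_i/X'_i)$ free over $X_i$.

Every tower has an extension of the same length with $X_0<X'_0$. To see this, choose $X'_0>X_0$, and build a continuous chain of models $X'_i$ and an increasing continuous chain of embeddings $f_i:X_i\to X'_i$, starting with the inclusion. At a successor step, realize the free extension of $f_i(\tp(b_i/X_i))$ to $X'_i$, and amalgamate so that $f_{i+1}(b_i)$ is this realization.

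We now define the rows $\langle X^\alpha_i\mid i\leq\omega\cdot\alpha\rangle$ for $\alpha<\omega_1$. Row $0$ is a single model. To form row $\alpha+1$, first extend row $\alpha$ as above. Then append $\omega$ new levels, whose elements $b_i$ realize the free extensions of all the $1$-types over $X^{\alpha+1}_{\omega\cdot\alpha}$. There are only countably many such types. At a limit $\delta$, take the union of each column $i<\omega\cdot\delta$, and let the last entry $Y_\delta$ be the union of these. By Lemma \ref{free}(\ref{cont}), each row extends the earlier ones.

Fix a limit $\delta$ and $i<\omega\cdot\delta$. A $1$-type $p$ over $X^\delta_i$ is free over $X^{\alpha+1}_i$ for some $\alpha<\delta$ with $i\leq\omega\cdot\alpha$. One of the elements $b_l$ appended in row $\alpha+1$ realizes over $X^{\alpha+1}_l$, and hence over $X^\delta_l$, the free extension of $p\rest X^{\alpha+1}_i$. So $b_l$ realizes $p$. Thus every $1$-type over an entry of row $\delta$ other than the last is realized in a later such entry.

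It follows that $X^\delta_0<Y_\delta$. Indeed, let $L=\bigcup_n L_n$ be a limit over $L_0=X^\delta_0$, with $L_{n+1}$ universal over $L_n$. Suppose that $h:X^\delta_i\to L_n$ is an embedding over $L_0$ and $x\in L$. Some $b_l$ realizes $h^{-1}(\tp(x/h[X^\delta_i]))$. Hence for all large enough $i'<\omega\cdot\delta$, the map $h$ extends to an embedding of $X^\delta_{i'}$ into some $L_{n'}$ with $x$ in its range. In $\omega$ steps we obtain $Y_\delta\cong L$ over $L_0$.

Now apply Lemma \ref{reflect} to the pairs $(X^\delta_0,Y_\delta)$.
\end{proof}

\begin{theorem}\label{step}
Suppose that the limit class $\C$ has existence and uniqueness.
\begin{enumerate}
\item\label{univ} If $(X,Y)\leq(X',Y')$ in $\C^+$, $X<X'$ and $Y'<Y''$, then $(X',Y'')$ is universal over $(X,Y)$. Hence $\C^+$ is a limit class.
\item\label{shape} Every limit over $(X,Y)$ in $\C^+$ has the form described in (1).
\item $\C^+$ has existence.
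\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $(X,Y)\leq(X_1,Y_1)$. By Lemma \ref{ext} we may enlarge this pair so that $X<X_1$, and so assume $X_1=X'$. Uniqueness amalgamates $Y_1$ with $Y'$ over $Y\cup X'$, and the amalgam embeds into $Y''$ over $Y'$. By Lemma \ref{free}(\ref{crit}) this gives an embedding of pairs.

(2) We build $X_n<P_n<W_n$, starting with $X_0=X$ and $P_0=Y$. Given these, choose $X_{n+1}>X_n$. Use Lemma \ref{ext} twice to get
\[(X_n,P_n)\leq(X_{n+1},P_{n+1})\quad\text{and}\quad(P_n,W_n)\leq(P_{n+1},W),\]
and take $W_{n+1}>W$. By Lemma \ref{free}(\ref{crit}) and (\ref{trans}), $(X_n,W_n)\leq(X_{n+1},W)$. So $(X_{n+1},W_{n+1})$ is universal over $(X_n,W_n)$, and the union $(X_\omega,W_\omega)$ is a limit over $(X,Y)$. The pairs $(X_n,P_n)$ and the pairs $(P_n,W_n)$ form $\leq$-chains. Hence $(X,Y)\leq(X_\omega,P_\omega)$ and $P_\omega<W_\omega$. Limits over $(X,Y)$ are unique, so this proves (2).

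(3) We first show:
\begin{itemize}
\item[$(*)$] If $(X,Y)\leq(X_\ell,Y_\ell)$ and $X_\ell\leq X_3$ for $\ell=1,2$, then the two pairs have an amalgam over $(X,Y)$ of the form $(X_3,Y_3)$, by maps that are the identity on $X_1$ and $X_2$.
\end{itemize}
Take $X_4>X_3$, and extend each $(X_\ell,Y_\ell)$ to a pair $(X_4,Y'_\ell)$. Amalgamate $Y'_1$ and $Y'_2$ over $Y\cup X_4$, and let $Y_3$ be a limit over the amalgam. Lemma \ref{free} shows that $(X_3,Y_3)$ is as required.

Now a \emph{tower} is a $\leq$-chain of pairs $Z_n=(X_n,Y_n)\in\C^+$, $n<\omega$, such that
\[X_{2n}<X_{2n+1}=X_{2n+2}\quad\text{and}\quad Y_{2n+1}<Y_{2n+2}.\]
By (1), $Z_{2n+2}$ is universal over $Z_{2n}$. So the union of a tower is a limit over $Z_0$. A tower $\langle Z'_n\rangle$ \emph{extends} $\langle Z_n\rangle$ if for all $n$ we have $Z_n\leq Z'_n$ and
\[(X_{2n},X_{2n+1})\leq(X'_{2n},X'_{2n+1}),\qquad
(Y_{2n+1},Y_{2n+2})\leq(Y'_{2n+1},Y'_{2n+2}).\]
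By Fact \ref{scott}(2), the columnwise union of a countable increasing chain of towers is a tower extending them all.

Every $Z'_0\geq Z_0$ begins an extension of $\langle Z_n\rangle$. Given $Z'_{2n}$, choose $X'_{2n+1}$ by Lemma \ref{ext} to satisfy the first displayed requirement, and then choose $Y'_{2n+1}$ by $(*)$. Given $Z'_{2n+1}$, put $X'_{2n+2}=X'_{2n+1}$ and choose $Y'_{2n+2}$ by Lemma \ref{ext} to satisfy the second. Then $Z_{2n+2}\leq Z'_{2n+2}$ by Lemma \ref{free}(\ref{crit}) and (\ref{trans}).

So there is a continuous chain of $\omega_1$ towers whose first entries are $<$-increasing in $\C^+$. Apply Lemma \ref{reflect}.
\end{proof}

\section{Countable Cubes}

As long as $\C_k$ is a limit class, put $\C_{k+1}=\C_k^+$. The members of these classes are called \emph{standard} cubes.

\begin{definition}
A cube $Z$ with vertices in $\C_0$ is \emph{full} if for each $s\neq\emptyset$ there is $P<Z(s)$ in $\C_0$ containing every $Z(t)$ with $t\subsetneq s$. For $m\geq1$, an $m$-cube is \emph{admissible} if it is full and has the form $(X,Y)$ with $X\leq Y$ in $\C_{m-1}$. We write $T(m)$ for the statement that every isomorphism between the boundaries of two admissible $m$-cubes extends to the cubes.
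\end{definition}

For $D\geq1$, our induction hypothesis $H(D)$ says:
\begin{enumerate}
\item[(i)] For $k<D$, $\C_k$ is a limit class with existence. For $k<D-1$ it has uniqueness.
\item[(ii)] For $1\leq m\leq D$, the class $\C_m$ consists exactly of the admissible $m$-cubes, it is closed under permuting directions, and $T(m)$ holds.
\end{enumerate}
By Theorems \ref{core} and \ref{ex0} and Fact \ref{limits}, $H(1)$ holds. The facets of a standard cube in the last direction are standard. So under $H(D)$, all faces of standard cubes of dimension $\leq D$ are standard.

\begin{lemma}\label{adm}
Assume $H(D)$.
\begin{enumerate}
\item If $(X,Y)\leq(X',Y')$ in $\C_D$, $X<X'$ and $Y'<Y''$, then $((X,Y),(X',Y''))$ is admissible. In particular, admissible $(D+1)$-cubes exist.
\item The proper faces of an admissible $(D+1)$-cube are standard.
\item $T(D+1)$ implies $H(D+1)$.
\end{enumerate}
\end{lemma}

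\begin{proof}
(1) We have $(X,Y)\leq(X',Y'')$ by Lemma \ref{free}(\ref{crit}). The cube is full because the standard cubes $(X,Y)$, $(X,X')$ and $(Y',Y'')$ are.

(2) A face that does not involve the last direction is a face of a standard cube. Any other proper face has the form $(F,F')$ with $F\leq F'$ standard. It inherits fullness, so it is admissible and hence standard.

(3) Let $X<X'$ and $(X,Y)\leq(X',Y_\ell)$ in $\C_D$ for $\ell=1,2$. Replacing each $Y_\ell$ by a limit over it gives two admissible cubes. Extend the identity on $Y\cup X'$ to the remaining vertices one at a time, in order of increasing $|s|$, using $T(|s|)$ at the vertex $s$. This shows that $\C_{D-1}$ has uniqueness. By Theorem \ref{step}, $\C_D$ is a limit class with existence.

By Theorem \ref{step}(\ref{shape}) and (1), the members of $\C_{D+1}$ are admissible. Any two admissible $(D+1)$-cubes are isomorphic, again one vertex at a time. So $\C_{D+1}$ is the class of admissible cubes. Fullness is invariant under permutations. Hence permuting the first $D$ directions preserves admissibility by $H(D)$, and exchanging the last two preserves it by Lemma \ref{sym}. These permutations generate all the others.
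\end{proof}

\section{Arrays}

Throughout this section we assume $H(D)$. We pass from countable cubes to uncountable ones, giving up one dimension for each successor cardinal. A cube is \emph{standard-like} if it is $Q$-like for a standard $Q$.

\begin{definition}
For $k+j\leq D$ we define a class $\C_k^j$ of $k$-cubes of cardinality $\aleph_j$. For cubes of that cardinality, $X<Y$ means $(X,Y)\in\C_{k+1}^j$. Let $\C^0_k=\C_k$. A cube belongs to $\C_k^{j+1}$ if it is the union of a continuous chain $\langle X_\alpha\mid\alpha<\omega_{j+1}\rangle$ in $\C_k^j$ with $X_\alpha<X_{\alpha+1}$ for all $\alpha$. Such a chain is called a \emph{resolution}.
\end{definition}

\begin{theorem}\label{arrays}
Let $k+j\leq D$, and let $\delta<\omega_{j+1}$ be a limit ordinal.
\begin{enumerate}
\item[(a)] The members of $\C_k^j$ are standard-like. The class is closed under permuting directions, and the $l$-dimensional faces of its members are in $\C^j_l$. In each direction the lower facet is $\leq$ the upper facet.
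\item[(b)] $\C_k^j$ is nonempty, and every isomorphism between the boundaries of two members extends to the members.
\item[(c)] If $k+j<D$ and $X\leq Y<Z$ in $\C_k^j$, then $X<Z$.
\item[(d)] If $k+j<D$ or $\cf(\delta)=\aleph_j$, then $\C_k^j$ is closed under unions of $\leq$-chains of length $\delta$.
\item[(e)] If $k+j<D$ and $X_i<X_{i'}$ in $\C_k^j$ for all $i<i'<\delta$, then $X_0<\bigcup_{i<\delta}X_i$.
\end{enumerate}
\end{theorem}

We first note some consequences of the theorem for a fixed $j$. Applying (b) one vertex at a time shows that all members of $\C_k^j$ are isomorphic. In the same way, every $k$-boundary with facets in $\C^j_{k-1}$ is the boundary of a member of $\C^j_k$. If $k+j<D$, each $X\in\C^j_k$ has an extension $Z>X$, unique over $X$ up to isomorphism. By (c), this $Z$ is universal over $X$ in $\C_k^j$. Finally, (c) and (e) show that $X_\alpha<X_\beta$ for all $\alpha<\beta$ in a resolution. So a resolution may be restricted to any club.

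\begin{proof}
We use induction on $j$. The case $j=0$ is contained in $H(D)$ and Facts \ref{scott} and \ref{limits}. Assume the theorem for $j$ and let $k+j+1\leq D$.

(a) A resolution is a $\leq$-chain of standard-like cubes. Its faces and permutations are resolutions. The last assertion holds for traces.

(b) A resolution can be built using the consequences above. Given an isomorphism $\partial X\cong\partial X'$, pass to a club on which it maps $\partial X_\alpha$ onto $\partial X'_\alpha$. Extend it to $X_0$ by (b) for $\C^j_k$. Pass from $X_\alpha$ to $X_{\alpha+1}$ by (b) for $\C_{k+1}^j$, and take unions at limits.

Next we show:
\begin{itemize}
\item[$(\dagger)$] If $k+j+1<D$ and $X\leq Y$ in $\C_k^{j+1}$, then $(X_\alpha,X_\beta)\leq(Y_\alpha,Y_\beta)$ for all $\alpha<\beta$ in some club.
\end{itemize}
By (a) and (b) there is $Z>Y$. Looking at traces, $(X,Z)$ is standard-like. So on a club we have $(X_\alpha,Z_\alpha)\leq(X_\beta,Z_\beta)$, and these pairs are standard-like. Since $k<D-1$, Lemma \ref{sym} applies to the traces and gives $(X_\alpha,X_\beta)\leq(Z_\alpha,Z_\beta)$. Exchanging two directions in a resolution of $(Y,Z)$ gives $(Y_\alpha,Y_\beta)<(Z_\alpha,Z_\beta)$ on a club. Now $(\dagger)$ follows from Fact \ref{scott}(2).

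(c) By $(\dagger)$, on a club we have $(X_\alpha,X_\beta)\leq(Y_\alpha,Y_\beta)<(Z_\alpha,Z_\beta)$. By induction, $(X_\alpha,X_\beta)<(Z_\alpha,Z_\beta)$. Exchanging two directions, we obtain a resolution of $(X,Z)$.

(d) We may assume that $\delta$ is regular. Let $X=\bigcup_{i<\delta}X_i$, and let $\langle X_{i,\alpha}\rangle_\alpha$ be a resolution of $X_i$.

Suppose $\delta\leq\aleph_j$, so that $k+j+1<D$. By $(\dagger)$ there is one club such that, for $\alpha<\beta$ in it, the cubes $(X_{i,\alpha},X_{i,\beta})$ form a $\leq$-chain in $i$. By induction its union is in $\C_{k+1}^j$. So the cubes $\bigcup_iX_{i,\alpha}$ resolve $X$.

Suppose $\delta=\aleph_{j+1}$. We build a resolution $\langle Z_\gamma\rangle$ of $X$ with $Z_\gamma\leq X$, starting from $X_{0,0}$. Given $Z_\gamma$, find $X_{i,\alpha}$ containing $Z_\gamma$ and the $\gamma$th element of $X$, and put $Z_{\gamma+1}=X_{i,\alpha+1}$. Then $Z_\gamma\leq X_{i,\alpha}<Z_{\gamma+1}$. At limits take unions. Here we need only (c) and (d) for $\C_k^j$, and $k+j<D$.

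(e) Again let $\delta$ be regular. If $\delta\leq\aleph_j$, then for $\alpha<\beta$ in one club the cubes $(X_{i,\alpha},X_{i,\beta})$ form a $<$-chain in $i$. Apply (e) for $\C^j_{k+1}$ and exchange two directions. If $\delta=\aleph_{j+1}$, the cubes $(X_0,X_i)$ for $i>0$ form a $\leq$-chain, by Lemma \ref{free}(\ref{crit}) applied to traces. Apply (d) for $\C_{k+1}^{j+1}$.
\end{proof}

When $k+j=D$, clause (d) says nothing about unions of small cofinality. It will be enough to enlarge them.

\begin{lemma}[Enlargement]\label{enlarge}
Let $k+j=D$, and let $X$ be the union of a $\leq$-chain in $\C^j_k$ of limit length $\delta<\omega_{j+1}$. Then there is $Y\in\C_k^j$ with $X\leq Y$ and $\partial Y=\partial X$.
\end{lemma}

\begin{proof}
Letters refer to Theorem \ref{arrays}. By (d) we may assume that $\delta$ is regular and less than $\aleph_j$. The cube $X$ is standard-like, and by (d) its proper faces belong to the classes $\C^j_l$.

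Suppose $k\geq1$, and write $X=(F,U)$. Take $U'>U$ and put $Y=(F,U')$. Then $Y\in\C_k^j$ by (c), and $X\leq Y$ by Lemma \ref{free}(\ref{crit}) applied to traces. Now treat the other directions one at a time. In direction $i$, let $F_i$ be the lower facet of $X$, and let $F'_i<U'_i$ be the facets of the current $Y$. Since $F_i\leq F'_i$, we may replace $F'_i$ by $F_i$. The new $Y$ is in $\C_k^j$ and is $\geq X$, for the same two reasons. At the end $\partial Y=\partial X$.

Suppose $k=0$. Take resolutions $\langle X_{i,\alpha}\rangle_\alpha$ of the members of the chain. For $\alpha$ in a club, the models $X_{i,\alpha}$ increase with $i$, and their union $Z_\alpha$ is in $\C_0^{j-1}$ by (d). The $Z_\alpha$ form a continuous chain with union $X$. Each step in a resolution of a member $Y$ of $\C_0^j$ is a universal extension. So we can embed this chain into that resolution step by step.
\end{proof}

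\section{Uniqueness of Cubes}

\begin{theorem}\label{unique}
$H(D)$ holds for every $D\geq1$.
\end{theorem}

\begin{proof}
Assume $H(D)$. By Lemma \ref{adm} it suffices to prove $T(D+1)$. Suppose that it fails.

For $j\leq D+1$, a \emph{$j$-problem} is a $(D+1-j)$-boundary whose facets are in $\C^j_{D-j}$. A \emph{solution} is a cube of cardinality $\aleph_j$ with this boundary such that its proper faces belong to the classes $\C^j_l$, and its lower facet in the last direction is $\leq$ its upper facet. The only $(D+1)$-problem is the empty one, and its solutions are the models of cardinality $\aleph_{D+1}$. So the following claim, for $j=D+1$ and $I=\emptyset$, contradicts Assumption \ref{assm}(\ref{embed}).

\begin{claim}
Every $j$-problem has a solution. For every placement of the problem, some solution does not fit it.
\end{claim}

Let $j=0$. By Lemma \ref{adm}, an admissible $(D+1)$-cube is a solution of its boundary. All $0$-problems are isomorphic, one vertex at a time. Since $T(D+1)$ fails, a given $0$-problem $S$ has two admissible solutions, with tops $N_1$ and $N_2$, that are not isomorphic over $S$.

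Suppose that both fit the same placement in $E(I)$. Amalgamating the two witnessing orders over $I$, we amalgamate $N_1$ and $N_2$ over $S$ in $\K$. By Theorem \ref{core}(\ref{dense}) there is such an amalgam in $\C_0$. Let $N$ be a limit over it. By fullness, $N_\ell$ is a limit over some $P_\ell$ containing $S$. So $N_\ell\cong N$ over $P_\ell$, and hence $N_1\cong N_2$ over $S$. This contradiction proves the claim for $j=0$.

Assume the claim for some $j\leq D$, and put $k=D-j$ and $\nu=\aleph_{j+1}$. Let $S$ be a $(j+1)$-problem. Write it as the union of a continuous chain $\langle S_\alpha\mid\alpha<\nu\rangle$ that induces a resolution $\langle F_\alpha\rangle$ of each facet $F$. If a placement $f$ of $S$ in $E(I)$ is given, we may assume $|I|\leq\nu$, because shrinking $I$ only makes it easier to fit $f$. Fix guesses $(J_\alpha,g_\alpha)$ for this $I$. We arrange that the elements of $S$ form a subset of $\nu$ with complement of size $\nu$, and we take all new elements from that complement.

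We build a $\leq$-chain of cubes $X_\alpha\in\C_k^j$ with $\partial X_\alpha=S_\alpha$. Theorem \ref{arrays} provides $X_0$. At a limit of cofinality $\aleph_j$, take the union, which is in $\C_k^j$ by Theorem \ref{arrays}(d). At any other limit, enlarge the union by Lemma \ref{enlarge}.

Given $X_\alpha$, the cubes $X_\alpha$ and $(F_\alpha,F_{\alpha+1})$, for $F$ a facet of $S$, are the facets of a $j$-problem $B_\alpha$. Let $(X_\alpha,X_{\alpha+1})$ be a solution of $B_\alpha$. It may happen that $J_\alpha\supseteq I$ is a well-order and that $g_\alpha$ is a $\K$-embedding of the top of $X_\alpha$ into $E(J_\alpha)$ extending $f\rest S_\alpha$. Then $g_\alpha$ and $f\rest S_{\alpha+1}$ form a placement of $B_\alpha$ in $E(J_\alpha)$. In this case we choose a solution that does not fit it.

Let $X=\bigcup_{\alpha<\nu}X_\alpha$. It is standard-like, so each lower facet is $\leq$ the opposite upper facet. Let $U=\bigcup_\alpha U_\alpha$ be a proper face of $X$. Then $U_\alpha<U_{\alpha+1}$, since $(U_\alpha,U_{\alpha+1})$ is a proper face of a solution. Replace $U_\delta$ by $\bigcup_{\alpha<\delta}U_\alpha$ at each limit $\delta$. By Theorem \ref{arrays}(c) and (d), the result is a resolution of $U$. So $X$ is a solution of $S$.

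Finally, suppose that $g$ and $J$ witness that $X$ fits $f$. By Lemma \ref{guess}, the guess is correct at some $\alpha$. Then $g$ and $J$ show that $(X_\alpha,X_{\alpha+1})$ fits the placement which it was chosen not to fit. This proves the claim and the theorem.
\end{proof}

\section{Transfer of Categoricity}\label{s:cat}

By Theorem \ref{unique}, Theorem \ref{arrays} now holds with no restriction on $k+j$. Let $\K^*$ consist of the models of $\K$ that are $L_{\infty,\omega}$-equivalent to the members of $\C_0$. By Theorem \ref{core}(\ref{same}) and Fact \ref{scott}, the relations $\pk$ and $\leq$ agree on $\K^*$, and $\K^*$ is the AEC generated by $\C_0$.

Recall from \cite[Chapter II]{Sh h} the notion of a \emph{type-full good $\mu$-frame}. Its models are the models of size $\mu$ of an AEC with L\"owenheim-Skolem number at most $\mu$, and they satisfy amalgamation, joint embedding, no maximal models and stability. They carry a non-forking relation on all non-algebraic $1$-types that satisfies invariance, monotonicity, local character, continuity, uniqueness, extension and symmetry.

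We quote the following from \cite{Vas2} and \cite{ShVa2}. The first paper shows that frames as below are successive successors of an $\omega$-successful good$^+$ frame. The second derives excellence and the transfer of categoricity from this. The two results are combined in the same way in \cite{Vas1}.

\begin{fact}\label{SV}
Assume $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n<\omega$. For each $n$, let $\K^n$ be an AEC with $\LS(\K^n)=\aleph_n$ which is categorical in $\aleph_n$ and has a type-full good $\aleph_n$-frame. Suppose that $\K^{n+1}_{\aleph_{n+1}}$ is the class of saturated models of $\K^n$ of cardinality $\aleph_{n+1}$, with the induced ordering. Then $\K^0$ has arbitrarily large models. If $\K^0$ is categorical in one uncountable cardinal, then it is categorical in all of them.
\end{fact}

\begin{lemma}\label{frames}
The AECs $\K^n$ generated by the classes $\C_0^n$ satisfy the hypotheses of Fact \ref{SV}, and $\K^0=\K^*$.
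\end{lemma}

\begin{proof}
By Theorem \ref{arrays}, $\C_0^n$ is closed under unions of chains of length $<\omega_{n+1}$, its members are isomorphic, and each has a proper universal extension. This gives amalgamation, joint embedding, no maximal models and stability. A member of $\C_0^{n+1}$ is the union of a chain of $\aleph_{n+1}$ universal extensions, so it is the saturated model of $\K^n$ of that size.

A type over $M\in\C_0^n$ is determined by its restrictions to submodels in $\C_0$. More precisely, suppose that $a\in N>M$ and $a'\in N'>M$ have the same such restrictions. We show by induction on $n$ that some isomorphism $N\cong N'$ over $M$ sends $a$ to $a'$. For $n=0$ this is Fact \ref{limits}(1). For $n>0$, take resolutions $(M_\alpha,N_\alpha)$ and $(M_\alpha,N'_\alpha)$ with $a\in N_0$ and $a'\in N'_0$. Apply the induction hypothesis at $\alpha=0$, and continue as in the proof of Theorem \ref{arrays}(b).

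Say that a type over $M$ is \emph{based on} a finite $c\in M$ if its restriction to $X$ is based on $c$ whenever $c\in X\pk M$ and $X\in\C_0$. Let $M<N$, let $(X,Y)$ be a trace of $(M,N)$, and let $a\in Y$. Larger traces are $\geq(X,Y)$, so Lemma \ref{free} gives:
\begin{itemize}
\item[$(\ddagger)$] Every base of $\tp(a/X)$ is a base of $\tp(a/M)$.
\end{itemize}
Hence every type over $M$ has a base. Also, every type over a submodel of $M$ in $\C_0$ extends to a type over $M$ with the same base: realize its free extension in a large enough trace.

For $M_0\pk M$ in $\C_0^n$, say that a type over $M$ \emph{does not fork over $M_0$} if it has a base in $M_0$. Invariance and monotonicity are clear. Local character holds because bases are finite. Uniqueness and extension follow from the last two paragraphs and Lemma \ref{free}(1), and free extensions of non-algebraic types are non-algebraic. Continuity follows from local character, extension and uniqueness.

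For symmetry, suppose that $M\pk M_b$, $b\in M_b$, and $\tp(a/M_b)$ does not fork over $M$. Choose $((M,A),(B,N))\in\C_2^n$ with $M_b\pk B$, and let $a'\in A$ realize $\tp(a/M)$. The trace of this square is standard, and so is its transpose. By Lemma \ref{free}(\ref{crit}) and $(\ddagger)$, neither $\tp(a'/B)$ nor $\tp(b/A)$ forks over $M$. By uniqueness, $a$ and $a'$ have the same type over $M_b$. Amalgamating over $M_b$ with $a'$ sent to $a$, we obtain a model containing $M$ and $a$ over which the type of $b$ does not fork over $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\K$ is categorical in some cardinal $\geq\aleph_\omega$ or in infinitely many $\aleph_n$. Then Assumption \ref{assm} holds. Fix an uncountable categoricity cardinal $\lambda$. By Lemma \ref{frames} and Fact \ref{SV}, $\K^*$ has models of all infinite cardinalities. So $\K^*$ is categorical in $\lambda$, and hence in every infinite cardinal.

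If $\K$ is categorical in an infinite cardinal $\kappa$, then $\K_\kappa=\K^*_\kappa$. Taking directed unions gives $\K_{\geq\kappa}=\K^*_{\geq\kappa}$. So the categoricity cardinals of $\K$ form an end segment. It remains to show that the sizes of the models in $\K\setminus\K^*$ are bounded below $H_1$.

Let $N\in\K\setminus\K^*$ be infinite. Since there are no maximal models, $N$ extends to a model of size $\geq\lambda$, which is in $\K^*$. So there is $N'\in\K^*$ with $N\pk N'$ and $\|N'\|=\|N\|$. As $N$ and $N'$ are not $L_{\infty,\omega}$-equivalent, there are a finite tuple $a\in N$ and an element $b\in N'$ such that
\begin{itemize}
\item[$(\circ)$] no $b'\in N$ satisfies $(N',a,b')\equiv_{\infty,\omega}(N',a,b)$.
\end{itemize}
Otherwise the finite partial maps from $N$ to $N'$ that preserve $L_{\infty,\omega}$-types, computed in $N'$, would form a back-and-forth system.

For $l<\omega$, let $\mathcal B_l$ be the class of structures $(N',N,a,b,F)$ such that $N\pk N'\in\K^*$, $a\in N^l$, $(\circ)$ holds, and $F$ is a bijection from $N'$ onto $N$. Order it by substructure together with $\pk$ in the first two coordinates. Because $\K$-embeddings within $\K^*$ are $L_{\infty,\omega}$-elementary, $\mathcal B_l$ is an AEC with L\"owenheim-Skolem number $\aleph_0$. It has no member of size $\geq\lambda$. For in such a member $N\in\K^*$, so $N\leq N'$, contrary to $(\circ)$.

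An AEC with L\"owenheim-Skolem number $\aleph_0$ whose models have sizes unbounded below $H_1$ has arbitrarily large models (see \cite{Ba}). So the sizes in each $\mathcal B_l$ are bounded below $H_1$. Since $\cf(H_1)>\aleph_0$, one bound serves for all $l$.
\end{proof}

\section{Concluding remarks}

We begin with the limits of Theorem \ref{main}. The class constructed in \cite{OA1} under CH has L\"owenheim-Skolem number $\aleph_0$, is categorical in all large cardinals, and is not categorical in $H_1$. Since $\diamondsuit_{<\omega}$ implies CH, we cannot allow maximal models. The examples of Hart and Shelah \cite{HaSh}, analyzed further in \cite{BaKo}, are categorical up to a prescribed $\aleph_n$ and nowhere above. So $\aleph_\omega$ is the first cardinal from which an upward transfer can hold in general.

Shelah and Villaveces \cite{ShVi} and VanDieren \cite{Van} developed amalgamation bases, splitting and towers in classes with no maximal models, but did not transfer categoricity. The closest earlier result is Vasey's \cite{Vas1}. Assuming GCH and weak diamonds at every cofinality, he showed that the categoricity spectrum of such a class is bounded or contains an end segment, and he described the spectrum above a limit of fixed points of the beth function. He allows any L\"owenheim-Skolem number. For $\LS(\K)=\aleph_0$, Theorem \ref{main} transfers upward from any single cardinal $\geq\aleph_\omega$ and downward to below $H_1$. Our diamonds are stronger than his, but they are needed only below $\aleph_\omega$.

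The induction on the dimension of a cube, with dimension traded for cardinality, is due to Shelah \cite{Sh87b}. Shelah and Vasey \cite{ShVa2} carried it out for systems of limit models in AECs. Our situation differs from theirs in two ways.
\begin{enumerate}
\item They start from $\omega$ successive good frames, whereas we use the cubes to construct the frames. The usual construction of frames from Ehrenfeucht-Mostowski models is not available to us, because until the end of the proof we do not know that those models lie in $\K^*$. An amalgam found in $E(I)$ can be brought back into $\K^*$ only when it is countable. For this reason Theorem \ref{unique} reduces every failure of uniqueness to a countable one.
\item Symmetry in dimension $D+1$ is known only after uniqueness in that dimension. So we guess only at the critical cofinality, where Theorem \ref{arrays}(d) does not need it. This is where the particular form of $\diamondsuit_{<\omega}$ comes from.
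\end{enumerate}

The array in Theorem \ref{ex0} is a version of the one in \cite{GVV}, with towers in the simplified style of \cite{Vas1}. Its rows of limit index play the part of the relatively full towers.

We have not answered Question \ref{q} for uncountable L\"owenheim-Skolem numbers. Countability is used in Fact \ref{scott} and Lemma \ref{based}. We also do not know whether Theorem \ref{main} can be proved in ZFC.

\end{document}
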